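# Equilibrium states for time-one maps of contact Anosov 3-flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study equilibrium states of the time-$t$ map of a three-dimensional contact Anosov flow, for potentials that vary freely along the flow. For all but countably many $t$, every $C^{1+\varepsilon}$ potential has a unique equilibrium state. This state is exponentially mixing, and its unstable conditionals determine it among all probability measures. The same holds for every $t\neq0$ and every Hölder potential that has no equilibrium state of zero entropy. That exception is real: we construct Hölder potentials with any given finite number of ergodic equilibrium states for time-one maps of geodesic flows in constant negative curvature.

## 1. Introduction

Let $g_t$ be a $C^\infty$ contact Anosov flow on a closed connected 3-manifold $M$, for instance the geodesic flow of a negatively curved surface. Let $X$ be its generator and put $f=g_1$. An *equilibrium state* of $\varphi\in C(M)$ is an $f$-invariant probability $m$ maximizing $h_m(f)+\int\varphi\,dm$. The maximum is the pressure $P(\varphi)$. For Hölder $\varphi$ and points $p,q$ on the same strong unstable leaf, put
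$$\Delta(q,p)=\exp\sum_{j\ge1}\big(\varphi(f^{-j}p)-\varphi(f^{-j}q)\big).$$

### Previous results

For averaged potentials $\varphi=\int_0^1\psi\circ g_t\,dt$, the theory reduces to that of the flow. The equilibrium state is unique [BR, CR1] and exponentially mixing [D, L, TZ]. It is determined by its unstable conditionals, and the horocyclic foliation has a unique transverse measure with Jacobian $\Delta$ [BL, CR2, CR3].

For partially hyperbolic maps with neutral center, Climenhaga, Pesin and Zelerowicz [CPZ] proved uniqueness for potentials with the Bowen property, also along the center. Carrasco and Rodriguez Hertz [CR1] treated center-constant potentials and the geometric potential. For time-one maps these results reach only flow-invariant equilibrium states. Tsujii's quasi-compactness theorem [T] allows perturbation of the geometric potential. I know of no earlier uniqueness theorem for general potentials, even real-analytic ones. The difficulty is that the Birkhoff sums of two nearby points on one flow line can drift apart linearly.

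Carrasco and Rodriguez Hertz ask the following questions about center isometries in the introduction of [CR1]:

- Which Hölder potentials admit conformal measures on unstable leaves?
- Does a continuous family of such measures always exist if the map is accessible?
- Do these measures determine the equilibrium state among all probabilities?

In [CR2, CR3] they also ask whether a unipotent flow has a unique quasi-invariant measure with a given Jacobian.

### New results

A family of measures on unstable leaves is *continuous* if, in each foliation box, the integral of a compactly supported continuous function over a plaque depends continuously on the plaque.

**Theorem A.** *For a Hölder potential $\varphi$ the following are equivalent.*

*(a) No equilibrium state has zero entropy; equivalently, $P(\varphi)>\max_m\int\varphi\,dm$ over invariant probabilities $m$.*

*(b) There is a continuous family $\mu^u$ of fully supported Radon measures on the strong unstable leaves with $\mu^u(fA)=\int_Ae^{P(\varphi)-\varphi}d\mu^u$.*

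*If they hold, then:*

1. *There is a unique equilibrium state $\mu$. It is exponentially mixing for Hölder observables.*
2. *$\mu$ is the only probability, invariant or not, whose unstable conditionals are proportional to $\Delta(q,\cdot)\mu^u$.*
3. *Up to a scalar, the strong unstable foliation has exactly one quasi-invariant transverse measure with Jacobian $\Delta$.*

Condition (a) holds, for example, when $\sup\varphi-\inf\varphi<h_{top}(f)$. For smooth potentials, only a periodic orbit can obstruct it.

**Theorem B.** *Suppose that $\varphi$ and $X\varphi$ are Hölder. Then either (a) holds, or some periodic orbit of $f$ carries an equilibrium state.*

**Corollary.** *Let $t>0$ not be a rational multiple of the period of a closed orbit. Then every $C^{1+\varepsilon}$ potential has a unique equilibrium state for $g_t$, and all conclusions of Theorem A hold.*

This follows by rescaling time. It covers all but countably many $t$. By the Hermite–Lindemann theorem it covers $t=1$ on every closed hyperbolic surface with algebraic traces, in particular on every closed arithmetic surface.

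**Theorem C.** *Let $0<\theta<1$ and $N\ge1$. There are a closed surface of constant negative curvature and a $\theta$-Hölder potential with the following properties.*

1. *The time-one map of the geodesic flow has exactly $N$ ergodic equilibrium states. All are Dirac masses.*
2. *There is no family $\mu^u$ as in (b).*
3. *The cocycle $\Delta$ is $C^\infty$ along horocycles, and the horocycle flow has $N$ mutually singular quasi-invariant probabilities with Jacobian $\Delta$.*

These maps are accessible center isometries with minimal strong foliations, so the second question has a negative answer. Theorem A answers the first and third for continuous families in our setting. Theorem C(3) answers the unipotent question negatively for cocycles that are smooth along orbits.

I do not treat higher dimensions or transversally differentiable cocycles. I also do not decide whether the second alternative of Theorem B can occur.

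**Method.** We reduce Theorem A to a renewal equation with periodic coefficients and show that cancellation at high frequencies forces its solutions to be equicontinuous. The cancellation is of Dolgopyat's type [D]. Obtaining it from additive combinatorics follows Bourgain–Dyatlov [BD] and, more closely, Khalil [K]. The passage from equidistribution to rigidity is the argument of Marcus [M] and [CR2, CR3]. Theorem B uses a recurrence argument, and Theorem C a KAM-type parameter exclusion.

Constants $C,c>0$ may change from line to line. We write $e(t)=e^{2\pi it}$, $\mathbb T=\mathbb R/\mathbb Z$ and $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j$. In §§2–6 we normalize $P(\varphi)=0$.

## 2. A renewal equation

### 2.1 Coding

Let $\alpha$ be the contact form. The weak invariant bundles are $C^{1+a}$ for some $a\in(0,1)$ [HK]. So are the strong bundles, which are their intersections with $\ker\alpha$.

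We use a Markov family of small rectangles [R] in the following standard form. There are finitely many strong stable arcs $I_i$, identified with intervals. The rectangles are $\bigcup_{y\in I_i}W(y)$, where $W(y)$ is a strong unstable arc through $y$. The backward return time $r$ is constant on each $W(y)$. The backward return map induces an expanding Markov map of $\bigsqcup I_i$. This map and $r$ are $C^{1+a}$ on each branch.

Let $(\Sigma,\sigma)$ be the one-sided subshift coding this map. We use the same letter for a sequence and the point it codes. The Markov property reads
$$W(x)=\bigcup_{\sigma y=x}g_{-r(y)}W(y),\tag{1}$$
with disjoint interiors. Every strong unstable leaf is a union of *tiles* $g_tW(x)$, $0\le t\le\max r$, with disjoint interiors. (For leaves meeting the unstable boundaries of the flow boxes, take a limit of tilings of nearby leaves.)

An admissible word $v$ determines a cylinder $[v]$, an interval $I_v$ and an inverse branch $y\mapsto vy$. Bounded distortion gives $|I_{vw}|\asymp|I_v||I_w|$. Put $r_m=\sum_{i=0}^{m-1}r\circ\sigma^i$ and $R=1+\max r$. The functions $y\mapsto r_{|v|}(vy)$ have derivatives $\varsigma_v(y)$ that are uniformly bounded in $C^a$.

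### 2.2 The equation

Fix a smooth $H:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $q\in g_\tau W(x)$ and $u\in C(M)$ put
$$\rho_{x,\tau}(q)=\exp\sum_{j\in\mathbb Z}\big[1_{j\ge1}\varphi(f^{-j}q)-H(j-\tau)\varphi(g_{\tau-j}x)\big],\qquad U_u(x,\tau)=\int_{g_\tau W(x)}u\,\rho_{x,\tau}\,dq,$$
where $dq$ is arclength. Define
$$\Phi(y,\tau)=\sum_{j\in\mathbb Z}\big[H(j-\tau)\varphi(g_{\tau-j}y)-H(j-\tau-r(y))\varphi(g_{\tau+r(y)-j}\sigma y)\big].$$

In both series the terms decay exponentially, and their Hölder constants grow at most exponentially. As in Sinai's lemma, the sums are therefore Hölder. The function $\Phi$ is $1$-periodic in $\tau$. By (1),
$$U_u=LU_u,\qquad\text{where}\quad LU(x,\tau)=\sum_{\sigma y=x}(e^\Phi U)(y,\tau-r(y)).\tag{2}$$

Thus $L$ is the transfer operator of $F(y,\tau)=(\sigma y,\tau+r(y))$. We let $F$ act on both $\Sigma\times\mathbb R$ and $\Sigma\times\mathbb T$. The Birkhoff sums $\Phi_m$ under $F$ telescope:
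$$\Phi_m(y,\tau)=\sum_{\tau<j\le\tau+r_m(y)}\varphi(g_{\tau-j}y)+O(1).\tag{3}$$

Decrease $a$ so that $\Phi$ is $a$-Hölder on each branch. Choose $\vartheta<1$ and a large $\Lambda>1/\vartheta$ with $|I_v|^a\le C\vartheta^{|v|}$ and $|I_v|\ge c\Lambda^{-|v|}$. Put $d(x,x')=\vartheta^n$, where $n$ is the length of the common prefix. Summing geometric series gives, for $|v|=m$,
$$|r_m(vx)-r_m(vx')|\le Cd(x,x'),\qquad|\Phi_m(vx,\tau)-\Phi_m(vx',\tau')|\le Cd(x,x')+Cm|\tau-\tau'|^a.\tag{4}$$

Finally put
$$\omega(v)=\max_{[v]\times\mathbb T}e^{\Phi_{|v|}},\qquad Z_m=\sum_{|v|=m}\omega(v).$$
Note that $\omega(vw)\le\omega(v)\omega(w)$.

### 2.3 Three lemmas

**Lemma 1.** *Fix $y$, integers $m\ge k$, and an interval $J$ of length at most $\Lambda^{-k}$. The words $v$ of length $m$ with $\varsigma_v(y)\in J$ have at most $C$ different suffixes of length $k$.*

*Proof.* Let $V$ be a local unit vector field along $E^u$, with flow $\psi_s$. Put $A(y,s)=\alpha(\partial_y\psi_sy)$. Cartan's formula gives $\partial_sA=d\alpha(V,\partial_y\psi_sy)$. This is bounded away from zero by the contact condition.

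Write $g_{-r_m(vy)}(vy)=\psi_{s_v(y)}y$. Differentiate in $y$ and apply $\alpha$, which annihilates $E^s$ and $E^u$. We get $-\varsigma_v(y)=A(y,s_v(y))$. So the points in question lie in a subarc of $W(y)$ of length $C\Lambda^{-k}$.

If $v$ has suffix $w$ of length $k$, its point lies in $g_{-r_k(wy)}W(wy)$. These arcs have disjoint interiors and length at least $c\Lambda^{-k}$. ∎

**Lemma 2.** *Let $x,y\in\Sigma$, $0<\delta\le1/2$ and $T\ge C\log(1/\delta)$. There are $y'$ and $m$ with $d(y',y)\le\delta$, $\sigma^my'=x$ and $|r_m(y')-T|\le\delta$.*

*Proof.* Take cylinders about $y$ and $x$ of diameter about $c\delta$. The flow boxes of height $c\delta$ over the corresponding strips of the rectangles contain balls of radius $\delta^C$. Exponential mixing of the contact volume [L], applied to bump functions, gives a backward orbit of length $T$ from the first box to the second. We may take it to avoid the boundaries of the rectangles. Replace the tail of its itinerary by $x$ and use (4). ∎

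**Lemma 3.** *There is a fully supported probability $\nu$ on $\Sigma\times\mathbb T$ with $L^*\nu=\nu$, and*
$$Z_m\le(2m)^C.\tag{5}$$
*Condition (a) is equivalent to*
$$\omega(v)\le Ce^{-\kappa|v|}\quad\text{for some }\kappa>0\text{ and all }v.\tag{H}$$

*Proof.* Let $\mathcal V_n$ be the set of words with $|r_{|v|}-n|\le C_0$ on $[v]$, where $C_0$ is a large constant. The sets
$$B_v=\bigcup\{g_tW(y):y\in[v],\ 0\le t\le R\},\qquad v\in\mathcal V_n,$$
cover $M$. By bounded distortion, each is covered by $C_\epsilon$ Bowen $(n,\epsilon)$-balls of $f^{-1}$, and each such ball meets boundedly many of them. By (3), the maximal $n$-th Birkhoff sum of $\varphi$ under $f^{-1}$ on $B_v$ is $\log\omega(v)+O(1)$. Hence $\frac1n\log\sum_{\mathcal V_n}\omega(v)\to P(\varphi)=0$. Words in $\mathcal V_n$ have length $\asymp n$ and $Z_m$ is submultiplicative, so $\frac1m\log Z_m\to0$.

By (4), $\int_0^1e^{\Phi_m(vx,\tau)}d\tau\ge cm^{-1/a}\omega(v)$. Hence $cm^{-1/a}Z_m\le\|L^m1\|_\infty\le Z_m$, and $L$ has spectral radius $1$ on $C(\Sigma\times\mathbb T)$. The Krein–Rutman theorem gives $\nu$. Lemma 2 shows that it has full support.

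For $|v|=m$ let $(y_v,\tau_v)$ realize $\omega(v)$. By Lemma 2, any point of $\Sigma\times\mathbb T$ has an $F^n$-preimage within $(2m)^{-1/a}$ of $F^m(y_v,\tau_v)$, with $n\le C\log2m$. Continue backwards along $v$ and use (4). This gives
$$\sum_{n\le C\log2m}L^{m+n}1\ge(2m)^{-C}Z_m$$
everywhere. Integration against $\nu$ proves (5).

Finally, (a) says that every invariant measure gives $\varphi$ a negative integral. This is equivalent to $S_n\varphi\le C-cn$, and hence by (3) to (H). ∎

## 3. A bilinear estimate

Assume (H) throughout §§3–5, except in the last paragraph of §5. We use the following part of Shmerkin's inverse theorem [S, Theorem 2.1, with $q=2$]. Here $\|\mu\|_2^2=\sum_x\mu(\{x\})^2$.

**Inverse theorem.** *Given $\delta>0$ and $D_0$, there are $D\ge D_0$ and $\epsilon>0$ such that the following holds for large $\ell$ and $N=2^{\ell D}$. Let $\mu,\nu_0$ be probabilities on $N^{-1}\mathbb Z\cap[0,1)$ with $\|\mu*\nu_0\|_2\ge N^{-\epsilon}\|\mu\|_2$. Then there are a set $E$ and a set of scales $S\subset\{0,\dots,\ell-1\}$ such that:*

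- *$\nu_0(E)\ge N^{-\delta}$ and $D|S|\le\log_2\|\mu\|_2^{-2}+\delta\ell D$;*
- *for $i\notin S$, the part of $E$ in any interval of length $2^{-iD}$ is covered by four intervals of length $2^{-(i+1)D}$.*

**Lemma 4.** *There is $\gamma_1>0$ such that the following holds for every $K$ and all $\xi\ge\xi_0(K)$. Suppose that $n\le K\log\xi$ and $\vartheta^{n/2}\le\xi^{-2}$. Let $x\in\Sigma$, let $1\le|w|\le n/2$, and let $y_0\in[w]$ be the left endpoint of $I_w$. Let $k\in\mathbb R$ satisfy $|k||I_w|\asymp\xi$. If $|A_v|\le\omega(v)$ and $|B_z|\le\omega(z)$, then*
$$\Big|\sum_{v,z}A_vB_z\,e\big(k\,\varsigma_v(y_0)(wzx-y_0)\big)\Big|\le\xi^{-\gamma_1}.$$
*The sum is over $|v|=n$ and $|z|=n-|w|$ with $vwzx$ admissible.*

*Proof.* Put $Y_z=(wzx-y_0)/(2|I_w|)\in[0,1/2]$ and
$$\nu_1=\sum_v\omega(v)\delta_{\varsigma_v(y_0)},\qquad\nu_2=\sum_z\omega(z)\delta_{Y_z}.$$
Both have mass at most $\xi^{o(1)}$ by (5). The constant $K$ enters only through such $o(1)$ terms. Apply Lemma 1 with suffix length $\lfloor\log\xi/\log\Lambda\rfloor$, then (H) to the suffix and (5) to the rest of the word. For a fixed small $\eta>0$ this gives
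$$\nu_1(J)\le\xi^{-4\eta+o(1)}\qquad\text{whenever }|J|\le1/\xi.\tag{6}$$

Choose $\delta$ small in terms of $\eta$, then $D_0$ large. Take $D,\epsilon$ from the inverse theorem, and $N=2^{\ell D}\in(2^{-D}\xi,\xi]$. If $\nu_2$ has mass at most $\xi^{-\delta}$, we are done. Otherwise let $\bar\nu_2$ be its normalization, and let $\nu_0$ be the image of $\bar\nu_2$ under rounding down to $N^{-1}\mathbb Z$.

*Sets with little branching have small mass.* Let $E$ and $S$ have the covering property in the inverse theorem. Cut $z=z_0\cdots z_{\ell-1}z'$, where $z_0\cdots z_i$ is the shortest prefix with $|I_{wz_0\cdots z_i}|\le2^{-(i+1)D}|I_w|$. Each $z_i$ has length $\asymp D$.

Given the earlier blocks, the possible $z_i$ have total weight at most $D^C$, by (5). Now suppose that $i\notin S$ and that $Y_z$ rounds into $E$. Then there are at most $C$ choices of $z_i$, because their rescaled intervals have disjoint interiors and length $\asymp2^{-(i+1)D}$. By (H) these choices have total weight at most $C2^{-cD}$. The tails $z'$ contribute $\xi^{o(1)}$. Hence
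$$\nu_0(E)\le\xi^{\delta+o(1)}D^{C\ell}\,2^{-cD(\ell-|S|)}.$$

*Flattening.* Suppose that $\|\mu\|_2^2\ge N^{-1+\eta}$ and that the inverse theorem applies. Then $\ell-|S|\ge(\eta-\delta)\ell$. For our choice of $\delta$ and $D_0$, the last estimate gives $\nu_0(E)<N^{-\delta}$, a contradiction. So, for every $\mu$,
$$\|\mu*\nu_0\|_2\le\max\big(N^{-\epsilon}\|\mu\|_2,\ N^{-(1-\eta)/2}\big).$$
Apply this repeatedly to the restrictions of convolution powers of $\nu_0$ to unit intervals. For $m=\lceil1/\epsilon\rceil+1$ we get $\|\nu_0^{*m}\|_2^2\le CN^{-1+\eta}$.

*Conclusion.* Let $\Omega(t)=\sum_zB_ze(tY_z)/\nu_2(\mathbb R)$. Both $\Omega^m$ and its derivative are Fourier transforms of complex measures dominated by $C\bar\nu_2^{*m}$. Smooth these measures at scale $c/\xi$ and apply Plancherel's theorem. With the Sobolev inequality on unit intervals, this gives
$$\sum_{|i|\le C\xi}\ \sup_{[i,i+1]}|\Omega|^{2m}\le C\xi\|\nu_0^{*m}\|_2^2\le C\xi^\eta.$$
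So $|\Omega|\le\xi^{-\eta/(2m)}$ on $[-C\xi,C\xi]$, except on $C\xi^{2\eta}$ unit intervals. By (6), our sum is at most
$$\xi^{o(1)}\int\big|\Omega(2k|I_w|s)\big|\,d\nu_1(s)\le\xi^{o(1)}\big(\xi^{-\eta/(2m)}+\xi^{-2\eta}\big).\qquad∎$$

## 4. The operator $L$ improves regularity

**Proposition 5.** *There is $\gamma>0$ with the following property. For each $s\in(0,1)$ there is $K$ such that, for all small $\delta$, some $m\le K\log(1/\delta)$ satisfies*
$$|L^mU(\zeta)-L^mU(\zeta')|\le\delta^\gamma\|U\|_{C^s(\Sigma\times J)}.$$
*Here $U$ is arbitrary, $\zeta=(x,\tau)$, $\operatorname{dist}(\zeta,\zeta')\le\delta$, and $J=[\tau-K\log(1/\delta),\tau+1]$.*

It is essential that $\gamma$ does not depend on $s$.

*Proof.* Put $b=\delta^{-1/4}$, $B=b^{1/s}$ and $Q=\lfloor b^\epsilon\rfloor$. The small number $\epsilon>0$ will be chosen independently of $s$. All words below have length $O_s(\log b)$, so $Z_m\le b^{o(1)}$.

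**Step 1: smoothing the weight.** Replace $e^\Phi$ by its Fejér mean of degree $Q$ in $\tau$. Call the resulting operator $\tilde L$, and let $\Pi_m$ be the product of weights that replaces $e^{\Phi_m}$. Then $\Pi_m=e^{\Phi_m}(1+O(mQ^{-a}))$, so
$$\|L^m-\tilde L^m\|_{\infty\to\infty}\le b^{-a\epsilon+o(1)}.\tag{7}$$
Estimate (4) holds for $\log\Pi_m$, uniformly in $Q$. The Fourier coefficients $\Pi_m^j$ of $\Pi_m$ in $\tau$ vanish for $|j|>mQ$. For $|v|=m$ they satisfy
$$|\Pi_m^j(vx)|\le2\omega(v),\qquad|\Pi_m^j(vx)-\Pi_m^j(vx')|\le C\omega(v)d(x,x').$$

For $k\in\mathbb R$ put $e_k(\tau)=e(k\tau)$. If $G$ is Lipschitz on $\Sigma$, then $\tilde L^m(Ge_k)=\sum_{|j|\le mQ}G_je_{k+j}$, where
$$G_j(x)=\sum_{\sigma^my=x}G(y)\Pi_m^j(y)\,e\big(-(k+j)r_m(y)\big).$$
Estimating term by term gives
$$\|G_j\|_\infty\le b^{o(1)}\|G\|_\infty,\qquad\operatorname{Lip}G_j\le b^{o(1)}\big(\vartheta^m\operatorname{Lip}G+(1+|k+j|)\|G\|_\infty\big).\tag{8}$$

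**Step 2: high frequencies.** Put $\|G\|_*=\|G\|_\infty+B^{-2}\operatorname{Lip}G$. Let $n$ be least with $\vartheta^{n/2}\le B^{-3}$. We claim that for $m=2n$ and $b/2\le|k|\le2B$,
$$\sum_j\|G_j\|_*\le b^{2\epsilon-\gamma_2+o(1)}\|G\|_*,\tag{9}$$
where $\gamma_2\in(0,1)$ does not depend on $s$ or $\epsilon$.

Assume $\|G\|_*\le1$. The Lipschitz part of the claim follows from (8). For the supremum part put $\xi=b^{a/4}$. Write $y=vy'$ and $y'=wzx$, where $|v|=|wz|=n$ and $w$ is the shortest prefix of $y'$ with $|I_w|\le\xi/|k|$. The cocycle identity for $\Pi$ gives
$$\Pi_{2n}^j(y)e\big(-(k+j)r_{2n}(y)\big)=\sum_{|i|\le nQ}\Big[\Pi_n^i(vy')e\big(-(k+i)r_n(vy')\big)\Big]\Big[\Pi_n^{j-i}(y')e\big(-(k+j)r_n(y')\big)\Big].$$

Fix $i$ and $w$. The second bracket does not depend on $v$ and has modulus at most $2\omega(w)\omega(z)$. Let $y_0$ be the left endpoint of $I_w$. Replace $y'$ by $y_0$ in $G(vy')\Pi_n^i(vy')$. Replace $r_n(vy')$ by $r_n(vy_0)+\varsigma_v(y_0)(y'-y_0)$. Each term changes by at most
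$$C\omega(v)\omega(w)\omega(z)\big(B^2\vartheta^n+\vartheta^{|w|}+|k||I_w|^{1+a}\big).$$
The last factor is $O(b^{-c})$ with $c$ independent of $s$ and $\epsilon$. Indeed, $c\Lambda^{-|w|}\le|I_w|\le2\xi/b$ and $|k||I_w|^{1+a}\le\xi(2\xi/b)^a$.

After these replacements, Lemma 4 bounds the sum over $v$ and $z$ by $4\omega(w)\xi^{-\gamma_1}$. Summing over $w$, $i$ and $j$ costs a factor $b^{2\epsilon+o(1)}$. This proves (9).

Take $\epsilon=\gamma_2/8$, and iterate (9) a number of times depending only on $s$. The frequencies move by $o(b)$ in total. We obtain $m=O_s(\log b)$ such that
$$\|\tilde L^m(Ge_k)\|_\infty\le B^{-3}\|G\|_*\qquad(b\le|k|\le B).\tag{10}$$

**Step 3: decomposition of $U$.** Take $K$ so large that all relevant preimages lie in $\Sigma\times J$, and normalize $\|U\|_{C^s(\Sigma\times J)}=1$. Extend $U$ by reflection to a function of period $2|J|$ in $\tau$. Take its Fejér mean with frequencies $|k|\le B$, and make the coefficients constant on cylinders of diameter $\asymp1/B$. This gives
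$$U=\sum_kG_ke_k+O(b^{-1}),\qquad\|G_k\|_\infty\le1,\quad\operatorname{Lip}G_k\le CB,$$
with $k\in(2|J|)^{-1}\mathbb Z$.

Apply $\tilde L^m$. By (10), the frequencies $|k|\ge b$ contribute $O(b^{-1})$. By (8), the frequencies $|k|<b$ contribute a function with Lipschitz constant at most $b^3$. It varies by at most $b^3\delta=b^{-1}$ between $\zeta$ and $\zeta'$. With (7), the total variation is at most $b^{-a\epsilon+o(1)}$. Take $\gamma=a\epsilon/5$. ∎

## 5. Proof of Theorem A

### 5.1 A renewal theorem

Lift $\nu$ to a periodic measure on $\Sigma\times\mathbb R$.

**Proposition 6.** *There is a positive Hölder function $\Psi=L\Psi$, $1$-periodic in $\tau$, with the following property. Let $s\in(0,a]$, let $U_0\in C^s$ be supported in $\Sigma\times[0,R]$, and put $U=\sum_{m\ge0}L^mU_0$. Then for $\tau\ge0$,*
$$U(x,\tau)=\nu(U_0)\Psi(x,\tau)+O(e^{-c\tau}\|U_0\|_{C^s}),$$
*with constants depending on $s$.*

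*Proof.* Normalize $\|U_0\|_{C^s}\le1$. Write $\|V\|_{s,t}$ and $|V|_t$ for the $C^s$ norm and the supremum norm on $\Sigma\times[t,t+1]$. By (4) and (5), the function $V=U$ satisfies
$$V=LV\ \text{ for }\tau\ge R,\qquad\|V\|_{s,t}\le C(1+t)^C\ \text{ for }t\ge0.\tag{11}$$

**Step 1: supremum bounds imply Hölder bounds.** Let $V$ satisfy (11). Put $s'=\min(s,\gamma)/3$ and
$$E_\beta(T)=\sup_{0\le t\le T}e^{\beta t}\|V\|_{s',t},\qquad D_\beta(T)=\sup_{0\le t\le T}e^{\beta t}|V|_t.$$
We claim that, uniformly in $T$ and in small $\beta\ge0$,
$$E_\beta(T)\le C+CD_\beta(T).\tag{12}$$

Consider $e^{\beta t}$ times the $s'$-Hölder quotient of two points of $\Sigma\times[t,t+1]$ at distance $\delta$. Fix a large $K'$ and a small $\delta_0$, and require $\beta K'\le s'$.

- If $\delta\ge\delta_0$, the quantity is at most $CD_\beta(T)$.
- If $\delta<\delta_0$ and $t\le K'\log(1/\delta)$, it is at most $C(1+t)^C\delta^{s-2s'}\le C$.
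- Otherwise $V=L^mV$ at both points, with $m$ given by Proposition 5 for the exponent $s'$. The quantity is then at most $C\delta^{\gamma-2s'}E_\beta(T)\le E_\beta(T)/2$.

This proves (12).

**Step 2: boundedness.** Integrate $U-LU=U_0$ against $\nu$ over $\{\tau<T\}$. This gives a conserved *flux*:
$$\int_{\{\tau<T\le\tau+r(x)\}}U\,d\nu=\nu(U_0)\qquad(T>R).\tag{13}$$
If $U_0\ge0$, the integrals of $U$ over the sets $\Sigma\times[t,t+1]$ are therefore bounded. Since $\nu$ is periodic and fully supported, $|U|_t\le\eta\|U\|_{s',t}+C_\eta$ for every $\eta>0$. Now (12) with $\beta=0$ shows that $\sup_t\|U\|_{s',t}<\infty$.

Fix one such $U$ with $\nu(U_0)=1$. Let $\Psi$ be a locally uniform subsequential limit of the Cesàro averages of $U(\cdot,\cdot+n)$. Then $\Psi$ is Hölder, periodic and nonnegative. It satisfies $L\Psi=\Psi$ and has flux $1$. It is positive by Lemma 2.

**Step 3: decay.** For general real $U_0$ put $V=U-\nu(U_0)\Psi$. After decreasing $s$, this function satisfies (11). Its flux is zero. So for every $T>R$ the slab $\Sigma\times[T-R,T]$ contains a point where $V\le0$.

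Consider the Markov chain that moves from $\zeta$ to $\zeta'\in F^{-1}\zeta$ with probability $e^{\Phi(\zeta')}\Psi(\zeta')/\Psi(\zeta)$. While $\tau\ge R$, the function $V/\Psi$ is a martingale along this chain.

Fix $\eta>0$. By Lemma 2 there are $m_\eta$ and $p_\eta>0$ with the following property. From any point with large $\tau$, the chain comes within $\eta^{1/s'}$ of $\{V\le0\}$ in at most $m_\eta$ steps, with probability at least $p_\eta$. Repeat this until the probability of failure is below $\eta$. Optional stopping, applied to $V$ and to $-V$, gives $T_\eta$ such that
$$|V|_t\le C\eta\sup_{t-T_\eta\le t'\le t}\|V\|_{s',t'}\qquad(t\ge T_\eta+R).$$
Thus $D_\beta(T)\le C_\eta+C\eta e^{\beta T_\eta}E_\beta(T)$. Choose $\eta$ small, then $\beta>0$ small. By (12), $E_\beta(T)$ is bounded. ∎

Let $u$ be Hölder on $M$. By (2), the function $U_0=H(\tau)U_u-L(H(\tau)U_u)$ is supported in $\Sigma\times[0,R]$, and $\sum_mL^mU_0=H(\tau)U_u$. Hence
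$$U_u(x,\tau)=\lambda(u)\Psi(x,\tau)+O(e^{-c\tau}\|u\|)\qquad(\tau\ge0).\tag{14}$$
Here and below $\|\cdot\|$ is any fixed Hölder norm. By (13), $\lambda$ is a positive functional with $\lambda(1)>0$. Rescale $\Psi$ so that $\lambda(1)=1$.

### 5.2 Leaf measures

A *test function* is a Hölder function $\chi$ on an unstable leaf, supported in an arc of length at most $2$. For any function on a leaf, put $\chi_n=(\chi e^{S_n\varphi})\circ f^{-n}$.

On a tile $A=g_tW(x)$ put $\rho_A=\rho_{x,t}$. Then $\rho_A\asymp1$ and $\rho_A(p)/\rho_A(q)=\Delta(q,p)$. Directly from the definitions,
$$\int(\rho_A1_A)_n\,u\,dq=U_u(x,t+n).$$
By (14), $\int(1_J)_n\,dq\le C$ for all arcs $J$ of bounded length.

Let $\chi$ be a test function and $m\le n$. Tile the leaf carrying $\chi_m$. On each tile $A$ meeting its support,
$$\chi_m=c_A\rho_A\big(\chi_A+O(e^{-cm}\|\chi\|)\big),$$
where $\chi_A$ is a value of $\chi$, $c_A>0$ and $\sum c_A\le C$. Therefore
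$$\int\chi_nu\,dq=\lambda(u)\sum_Ac_A\chi_A\Psi(x_A,t_A)+O\big((e^{-cm}+e^{-c(n-m)})\|\chi\|\|u\|\big).$$
The sum on the right does not depend on $n$. Taking $u=1$ and $m=\lfloor n/2\rfloor$, and comparing $n$ with $n+1$, we see that $\int\chi_n\,dq$ converges exponentially. Call the limit $\mu^u(\chi)$. Then
$$\int\chi_nu\,dq=\mu^u(\chi)\lambda(u)+O(e^{-cn}\|\chi\|\|u\|).\tag{15}$$

This defines a Radon measure $\mu^u$ on each leaf. The identity $\mu^u(\chi_1)=\mu^u(\chi)$ is the transformation rule in (b). Tiles have positive measure, so by that rule all open arcs do. The family is continuous, being a uniform limit of continuous families. This proves (a) ⇒ (b).

### 5.3 Equidistribution

Let $k(q,p)$ be a smooth even bump function of the signed leaf distance, supported in $[-1,1]$ and with $\int k(q,p)\,dq=1$. Put
$$\mathcal Ku(q)=\int k(q,p)\Delta(q,p)u(p)\,d\mu^u(p).$$
The approximations to $\mathcal Ku$ supplied by (15) converge exponentially and have Hölder norms at most $C^n\|u\|$. So $\mathcal Ku$ is Hölder, possibly with a smaller exponent, with norm at most $C\|u\|$.

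Let $J$ be a bounded enlargement of the support of $\chi$. For $p,q$ at leaf distance at most $1$,
$$\chi_n(p)=\Delta(q,p)\chi_n(q)+O\big(e^{-cn}\|\chi\|(1_J)_n(q)\big).$$
Multiply by $k(q,p)u(p)$, integrate against $dq\,d\mu^u(p)$, and use (15). With $\mu(u):=\lambda(\mathcal Ku)$ we obtain
$$\int\chi\cdot u\circ f^n\,d\mu^u=\int\chi_nu\,d\mu^u=\mu^u(\chi)\mu(u)+O(e^{-cn}\|\chi\|\|u\|).\tag{16}$$
In particular $\mu$ is an $f$-invariant probability.

### 5.4 Rigidity, mixing and uniqueness

Let $\mathcal G$ be the set of probabilities that have the form
$$\int\Delta(q,\cdot)\,\mu^u|_{\text{plaque of }q}\ d\eta(q)\tag{17}$$
in each foliation box, for some measure $\eta$ on a transversal. The transformation rule for $\mu^u$ shows that $f_*\mathcal G=\mathcal G$.

For $\chi\ge0$, the measure $\chi_n\mu^u$ has the form (17) in each box, up to an error of mass $O(e^{-cn})$. This form passes to weak limits because $\mu^u$ is continuous. Hence $\mu\in\mathcal G$.

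For any $m\in\mathcal G$, a partition of unity and (16) give
$$\int v\cdot u\circ f^n\,dm=m(v)\mu(u)+O(e^{-cn}\|u\|\|v\|).$$
The constants do not depend on $m$, because the masses of plaques are bounded below. Taking $m=\mu$ proves exponential mixing. Applying the estimate to $f_*^{-n}m$ with $v=1$ gives $m(u)=\mu(u)+O(e^{-cn}\|u\|)$. So $\mathcal G=\{\mu\}$, which is assertion 2.

The local measures (17) agree on overlaps exactly when $\eta$ is quasi-invariant under holonomy with Jacobian $\Delta$, and they determine $\eta$. This gives assertion 3.

We now use [CR1, Theorem B]. It states that if a $C^2$ center isometry and a Hölder potential admit a fully supported family $\mu^u$ with the transformation rule in (b), then an invariant probability is an equilibrium state if and only if its unstable conditionals are absolutely continuous with respect to $\mu^u$.

Thus $\mu$ is an equilibrium state. Let $m$ be another. By approximation, the convergence in (16) holds for all $\chi\in L^1(\mu^u)$ supported on a plaque. Dominated convergence then gives $m(u)=\int u\circ f^n\,dm\to\mu(u)$. This completes assertion 1.

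It remains to prove (b) ⇒ (a). By continuity, compactness and full support, arcs of length between $1/2$ and $2$ have measure $\asymp1$. Fix $p$, and let $B_n$ be the $f^n$-preimage of the unstable arc of radius $1$ about $f^np$. The transformation rule and bounded distortion along unstable leaves give $\mu^u(B_n)\asymp e^{S_n\varphi(p)}$. They also give $\mu^u(B_n\setminus B_{n+n_0})\ge c\mu^u(B_n)$, where $n_0$ is chosen so that $f^{-n_0}$ at least halves unstable lengths. So $\mu^u(B_n)$ decays exponentially, uniformly in $p$. Thus $S_n\varphi\le C-cn$, which is (a). ∎

## 6. Proof of Theorem B

Assume that $\varphi$ and $X\varphi$ are Hölder and that (H) fails. Differentiating the series for $\Phi$ shows that $\partial_\tau\Phi$ is Hölder. We may assume that its exponent is $a$.

By subadditivity, $\max\Phi_n\ge0$ for all $n$. So $F$ has an ergodic probability $\mathfrak m$ on $\Sigma\times\mathbb T$ with $\int\Phi\,d\mathfrak m\ge0$. Let $\mathfrak m_\Sigma$ be its projection to $\Sigma$. Jensen's inequality gives
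$$h(\mathfrak m_\Sigma)+\int\Phi\,d\mathfrak m\le\lim\tfrac1n\log Z_n=0.$$
Hence both terms vanish. We show that $\mathfrak m$ is carried by a periodic orbit.

**Step 1: a derivative bound.** By (5), for large $C_1$ we have
$$G(\tau):=C_1\log2n-\Phi_n(y,\tau)\ge1.$$
The derivative $G'$ is $a$-Hölder with constant $Cn$. For $t_0=n^{-1/(1+a)}$, Taylor's formula gives $0\le G(\tau\pm t_0)\le G(\tau)\pm t_0G'(\tau)+C$. Therefore
$$|(\log G)'|\le Cn^{1/(1+a)}.\tag{18}$$

**Step 2: concatenating loops.** Fix $\epsilon>0$ with $1-\epsilon-\frac{1+2\epsilon}{1+a}\ge2\epsilon$. For large $j$ put
$$\delta=2^{-j},\qquad N=\delta^{-1-2\epsilon},\qquad J=\lfloor\delta^{-\epsilon}\rfloor.$$
Fix an integer $K$ with $\vartheta^K\le1/2$. A *cell* of level $j$ is the product of a cylinder of length $Kj$ and a dyadic arc of length $\delta$. A *loop* at a cell is an orbit segment from $(y,\tau)$ to $F^n(y,\tau)$ with both ends in that cell. Its *word* is $y_0\cdots y_{n-1}$, and its *value* is $\Phi_n(y,\tau)$.

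Take $J$ loops at one cell, of lengths at most $4N$, with words $v_i$ and values $S_i$. We claim that
$$\log\omega(v_1\cdots v_J)\ge\sum_i\big(S_i-\delta^\epsilon(1+|S_i|)\big).\tag{19}$$
To see this, take $(y_*,\tau_*)$ in the cell and follow the orbit of $(v_1\cdots v_Jy_*,\tau_*)$. At the start of the $i$-th block, its itinerary agrees with that of the $i$-th loop for $|v_i|+Kj$ symbols. By (4), each block changes $\tau$ by $O(\delta)$ modulo $1$. So the phase differs from that of the loop by $O(J\delta)$.

Now $J\delta N^{1/(1+a)}\le\delta^{2\epsilon}$. By (4) and (18), the Birkhoff sum over the block differs from $S_i$ by $O(\delta^{2\epsilon}(\log N+|S_i|))$. This proves (19).

Repeat a single loop $J$ times and compare (19) with (5). It follows that every loop of length at most $N$ has value at most $\delta^{\epsilon/2}$.

**Step 3: typical first returns cost almost nothing.** Since $h(\mathfrak m_\Sigma)=0$, the Shannon–McMillan–Breiman theorem shows that the cylinder of length $Kj$ about a typical point has mass at least $\delta^{\epsilon/2}$ for large $j$. The cells whose mass is less than $\delta^{1+\epsilon/2}$ times that of their cylinder have total mass at most $\delta^{\epsilon/2}$. By Borel–Cantelli, the cell of a typical point has mass at least $\delta^{1+\epsilon}$ for all large $j$.

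Condition $\mathfrak m$ on such a cell. Let $n$ and $S$ be the length and value of the first return loop. Kac's formula gives $\mathbb En\le\delta^{-1-\epsilon}$ and $\mathbb ES=0$. By Step 2 and (5),
$$\mathbb ES^+\le\delta^{\epsilon/2}+C\,\mathbb E[1_{n>N}\log2n]\le\delta^{\epsilon/2}+C\frac{\log2N}{N}\mathbb En\le2\delta^{\epsilon/2}.$$
Hence $\mathbb P(n>N)\le\delta^\epsilon$ and $\mathbb P(|S|>\delta^{\epsilon/4})\le4\delta^{\epsilon/4}$.

Apply Borel–Cantelli again. For almost every $(y,\tau)$ and all large $j$, the first return loop at level $j$ has length at most $N$, and its value tends to $0$ as $j\to\infty$. Call its word $u_j$.

**Step 4: the itinerary is periodic.** Cells are nested. So $u_j$ and $u_{j+1}$ are both words of loops at the same cell of level $j$, of length at most $4N$.

If these words do not commute, they generate a free monoid. Then (19) gives $2^J$ distinct words of length at most $4JN$, each of weight at least $e^{-o(J)}$. For large $j$ this contradicts (5).

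So $u_j$ and $u_{j+1}$ commute for all large $j$. All these words are then powers of one primitive word $w$. The first $|u_j|+Kj$ symbols of $y$ have period $|u_j|$, so $y=w^\infty$.

**Step 5: the period is rational.** Suppose that $r_{|w|}(w^\infty)$ is irrational. Then the conditional measure of $\mathfrak m$ over $w^\infty$ is Lebesgue measure. So the $C^1$ function $\Phi_{|w|}(w^\infty,\cdot)$ has mean zero. The Denjoy–Koksma inequality and (4) give integers $q_1<q_2<\cdots$ with $\Phi_{q_i|w|}\ge-C$ on $[w^{q_i}]\times\mathbb T$.

Choose a cycle $w'$ of the subshift that starts with the same symbol as $w$ and does not commute with it. For any $I$ and $n$, consider the $I^n$ distinct words
$$w'w^{q_{i_1}}\cdots w'w^{q_{i_n}},\qquad1\le i_1,\dots,i_n\le I.$$
They have length at most $C_In$ and weight at least $e^{-Cn}$, with $C$ independent of $I$. For $I>e^C$ this contradicts (5).

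So $\mathfrak m$ is carried by a periodic orbit of $F$, through $(y,\tau)$ say. For some integer $T\ge1$, the map $g_{-T}$ contracts $W(y)$ into itself. Thus the backward $f$-orbit of $g_\tau y$ converges to a periodic orbit of $f$. By (3), the mean of $\varphi$ on this orbit is $0=P(\varphi)$. ∎

## 7. Proof of Theorem C

We place sharp maxima of the potential at $N$ fixed points on a closed geodesic. An excursion away from that geodesic shifts the position along it. We choose the surface so that excursions returning close to a maximum have small total weight.

### 7.1 A monotone family of surfaces

Double a hyperbolic pair of pants with boundary lengths $\ell,2,2$, where $\ell=e^{-s}$ is small. Let $\gamma$ be the closed geodesic of length $\ell$. Let $\mathfrak g_s$ be $\ell^{-2}$ times the hyperbolic metric, so that $\gamma$ has length $1$.

Consider the collar about $\gamma$ of hyperbolic half-width $\varrho$, where $\ell\cosh\varrho=1$. It is embedded by the collar lemma, and on it
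$$\mathfrak g_s=(\varrho/\ell)^2du^2+\cosh^2(\varrho u)\,dx^2,\qquad|u|\le1,\ x\in\mathbb T.$$
Both coefficients are nondecreasing in $s$, and the second equals $1$ on $\gamma$.

The complement of the collar consists of four truncated right-angled hexagons. In the hyperbolic metric they depend smoothly on $\ell$ down to $\ell=0$, where the truncating curve becomes a horocycle. Identify them smoothly for different $\ell$, with constant speed along their sides. On this complement $\partial_s\mathfrak g_s=(2+O(\ell))\mathfrak g_s$.

Restrict $s$ to a compact interval of large values. For unit vectors $v$ we then have
$$0\le\partial_s\mathfrak g_s(v,v)\le C\operatorname{dist}(v,\pm\dot\gamma),\qquad\partial_s\mathfrak g_s(v,v)\ge1\ \text{ outside the collar}.\tag{20}$$

Let $\Gamma$ be the deck group. Let $A$ be a lift of $\gamma$, and write $\gamma$ also for the unit translation along $A$. Let $o\in A$ lie over $x=0$. Choose a bounded fundamental domain $\mathcal F$ containing the part $-\frac1{2N}\le x<1-\frac1{2N}$ of the collar of $A$.

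Suppose that a lifted geodesic lies in $b_i\mathcal F$ at time $i$, where $b_i\in\Gamma$. Its $i$-th *letter* is $b_i^{-1}b_{i+1}$. All letters belong to a finite set independent of $s$. For a word $w$ with product $\bar w\notin\langle\gamma\rangle$, define the *shift*
$$\Theta_s(w)=\lim_{n\to\infty}\big(d_s(\gamma^{-n}o,\bar w\gamma^no)-2n\big).$$
The limit is finite because the distinct axes $A$ and $\bar wA$ have no common endpoint. For $s<s'$ we claim that
$$c(s'-s)\le\Theta_{s'}(w)-\Theta_s(w)\le C|w|(s'-s).\tag{21}$$

For almost every $s$, the derivative of the distance in the definition is $\frac12\int\partial_s\mathfrak g_s$ along the minimizing geodesic. This geodesic passes from the collar of $A$ to that of $\bar wA$, so (20) gives the lower bound. It stays within bounded distance of $A\cup[o,\bar wo]\cup\bar wA$. The part near $[o,\bar wo]$ has length $O(|w|)$. Each part near an axis is exponentially close to that axis away from its ends, so it contributes $O(1)$ by (20). This proves (21).

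### 7.2 The potential

Let $E$ be the set of the $N$ vectors $\dot\gamma$ based at $x\in N^{-1}\mathbb Z$. They are fixed by $f$. Near $p\in E$ use the coordinates $h^u_{x_1}h^s_{x_2}g_tp$, where $h^u,h^s$ are the horocycle flows. In them,
$$f(x_1,x_2,t)=(e^\ell x_1,e^{-\ell}x_2,t).$$

Fix a small $\epsilon_0$. Let $\psi=|t|^\theta+x_1^2+x_2^2$ on the $\epsilon_0$-neighborhood of $E$, and interpolate to the constant $1$ with a smooth cutoff. Then $\psi$ is $\theta$-Hölder and vanishes exactly on $E$. It has bounded derivatives of all orders along $h^u$. We first study the potential $-\beta\psi$ for large $\beta$.

Choose $\eta>0$ with $\eta':=1-\theta(1+\eta)>0$. We will choose a large integer $B$, then a small $\delta_0$, then a large $\beta$. Put
$$\delta_j=B^{-j}\delta_0,\qquad T_j=\delta_j^{-1/(1+\eta)}.$$

A *run* of an orbit segment is a maximal block of integer times spent within $\epsilon_0$ of $E$. Every letter in a run is $\gamma$. The letters at other times are called *free*. A run of length $T$ is *resonant* if $T\ge T_0$ and it comes within $T^{-1-\eta}$ of $E$. Its *level* is then the $j$ with $T_j\le T<T_{j+1}$.

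A *marked word* is a sequence of free letters, resonant runs and nonresonant runs, with no two runs adjacent. Its *weight* is the product of the following factors:

- $e^{-c\beta}$ for each free letter;
- $e^{-c\beta T^{\eta'}}$ for each nonresonant run of length $T\ge T_0$;
- $1$ for every other run.

For small $c$, the weight bounds $e^{-\beta S_n\psi}$ on any segment with that marked word. Indeed, $t$ is constant along a run, and $x_1,x_2$ are exponentially small at its midpoint. So $|t|\ge cT^{-1-\eta}$ on a long nonresonant run.

Let $w$ be the word between two resonant runs of level at least $j$. We claim that
$$\bar w\notin\langle\gamma\rangle,\qquad\operatorname{dist}(\Theta_s(w),N^{-1}\mathbb Z)\le C\delta_j.\tag{22}$$
The lifted orbit passes within $\delta_j$ of a lift of a vector of $E$ on $A$. An integer time later, it passes within $\delta_j$ of one on $\bar wA$. If these axes coincided, convexity would keep all intermediate iterates within $C\delta_0<\epsilon_0$ of $E$, and the two runs would be one.

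For the second assertion, join $\gamma^{-n}o$ to $\bar w\gamma^no$ through the base points of the two lifts. This path has length in $N^{-1}\mathbb Z+O(\delta_j)$ and turns by angles $O(\delta_j)$. So its length exceeds the distance between its ends by $O(\delta_j)$.

### 7.3 Choosing the parameter

We construct nested closed parameter intervals $\mathcal I_j$ of length $\delta_j$, and sets $\mathcal W_j$ of marked words. Take any $\mathcal I_0$. Let $\mathcal W_0$ consist of the words with at least one free letter and no resonant run.

For $j\ge1$, a *candidate* is a concatenation of $k\ge1$ words of $\mathcal W_{j-1}$, separated by resonant runs of level $j-1$. Divide $\mathcal I_{j-1}$ into $B$ equal parts. Once one part is chosen as $\mathcal I_j$, let $\mathcal W_j$ be the set of candidates that satisfy (22) for some $s\in\mathcal I_j$.

Put
$$\Xi_j(n)=\prod_{i\ge j}(1+\delta_in),\qquad Y_j=\sum_{w\in\mathcal W_j}\operatorname{weight}(w)\,\Xi_j(|w|).$$
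We have $\Xi_j(n+n')\le\Xi_j(n)\Xi_j(n')$ and $\Xi_0(n)\le e^{C\log^22n}$. It follows that $Y_0\to0$ as $\beta\to\infty$. If $\delta_0$ is small in terms of $B$, then also $\Xi_{j-1}(T_j)\le e^{2B\delta_jT_j}\le2$.

By (21), a candidate $w$ belongs to $\mathcal W_j$ for at most $C_2(1+\delta_{j-1}|w|)$ of the $B$ choices of $\mathcal I_j$. The constant $C_2$ does not depend on $B$, $\delta_0$ or $\beta$. By averaging, some choice satisfies
$$Y_j\le\frac{C_2}B\sum_{k\ge1}Y_{j-1}^k(2T_j)^{k-1}.$$
If $T_jY_{j-1}\le1/4$, the right side is at most $2C_2Y_{j-1}/B$.

Choose $B$ with $2C_2B^{-\eta/(1+\eta)}\le1/2$. Then choose $\delta_0$ small, and $\beta$ so large that $T_1Y_0\le1/4$. Induction gives
$$T_{j+1}Y_j\le2^{-j-2}\qquad(j\ge0).\tag{23}$$
From now on let $s$ be the point of $\bigcap_j\mathcal I_j$.

### 7.4 Conclusion

Consider a word that actually occurs between two resonant runs of level at least $j$, and contains no such run. By (22) and induction on $j$, it belongs to $\mathcal W_j$.

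Now consider a word that occurs immediately after a resonant run and contains no run of higher level. Reading through the levels in decreasing order, we can write it as follows. For each $j$ there are some blocks, each consisting of a word of $\mathcal W_j$ followed by a run of level $j$. After all these blocks comes a word with no resonant run. By (23), all words of this form have total weight at most
$$C_*:=C\prod_{j\ge0}(1-T_{j+1}Y_j)^{-1}<\infty.\tag{24}$$
The same bound holds for words that precede a resonant run.

Cut an orbit segment of length $n$ at a resonant run of highest level, if it has one. We see that the marked words of length $n$ that occur have total weight at most $C+nC_*^2$. The segments with a given word start in $\mathcal F$ and end in one translate of $\mathcal F$. So they are covered by $C_\epsilon$ Bowen $(n,\epsilon)$-balls. Therefore $P(-\beta\psi)\le0$.

Set $\varphi=-2\beta\psi$. Every invariant probability satisfies
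$$h_m(f)+\int\varphi\,dm\le-\beta\int\psi\,dm.$$
Hence $P(\varphi)=0$, and the equilibrium states are exactly the probabilities on $E$. This is assertion 1. Assertion 2 follows from Theorem A.

Let $p\in E$ and $q\in W^u(p)$. The orbit of $q$ up to time $-1$ consists of an infinite run followed by a finite marked word $w$. The infinite run comes arbitrarily close to $E$, so it acts as a resonant run of every level. Hence (24) applies to these words $w$. Moreover,
$$\Delta(p,q)=\exp\sum_{j\ge1}\varphi(f^{-j}q)\le\operatorname{weight}(w).$$
The points $q$ with a given $w$ lift to a single horocycle, with base points in a single translate of $\mathcal F$. They therefore occupy bounded length. Thus
$$\int_{W^u(p)}\Delta(p,q)\,dq<\infty.$$

After normalization, $\Delta(p,q)\,dq$ is a probability that is quasi-invariant under $h^u$ with Jacobian $\Delta$. Distinct points of $E$ lie on distinct horocycles, so these $N$ measures are mutually singular. Finally,
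$$\log\Delta(q,h^u_xq)=\sum_{j\ge1}\big[\varphi(h^u_{e^{-j\ell}x}f^{-j}q)-\varphi(f^{-j}q)\big]$$
can be differentiated term by term in $x$ to any order. This proves assertion 3. ∎
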